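\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\id}{\operatorname{id}}
\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{defn}[theo]{{\sc Definition}}
\newtheorem{conj}[theo]{{\sc Conjecture}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}

\title[Domains observable from every arc]{Convex domains in which the Schr\"odinger equation is observable from every arc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the disc, a solution of the Dirichlet Schr\"odinger equation can be observed from any arc of the boundary, however short. Is there another smooth plane domain of positive boundary curvature with this property? We show that there is none. The obstruction is dynamical: every such billiard table other than the disc has a KAM island whose trajectories avoid a boundary arc. No integrability, analyticity or genericity is assumed. We prove that a table without such islands is integrable near its boundary, and then apply the recent solution of the near-boundary Birkhoff conjecture.
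\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Our subject is the extent to which the shape of a plane domain is determined by the impossibility of hiding a quantum particle in it. By an {\it oval} we mean a bounded convex domain $\Omega\subset\R^2$ whose boundary is $C^\infty$ and has positive curvature. Let $\Delta\le 0$ be its Dirichlet Laplacian. The Schr\"odinger equation is {\it observable} from an open arc $\Gamma\subset\partial\Omega$ if there are $T,C>0$ such that
\begin{equation}\label{OB}
\|\nabla u\|^2_{L^2(\Omega)}\le C\int_0^T\|\partial_\nu e^{it\Delta}u\|^2_{L^2(\Gamma)}\,dt\qquad(u\in H^1_0(\Omega)).
\end{equation}
It is observable from a relatively open set $\omega\subset\overline\Omega$ if there are $T,C>0$ such that
\begin{equation}\label{OI}
\|u\|^2_{L^2(\Omega)}\le C\int_0^T\|e^{it\Delta}u\|^2_{L^2(\omega)}\,dt\qquad(u\in L^2(\Omega)).
\end{equation}
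By duality, these inequalities express exact controllability from $\Gamma$ and from $\omega$.

Lebeau \cite{Le} proved observability under the geometric control condition, which asks that every billiard ray reach the observed region. The condition is not necessary. Any non-empty open set suffices on a flat two-torus \cite{J} and on a closed surface of negative curvature \cite{DJN}. In an oval, whispering gallery waves force the observed region to reach the boundary. Anantharaman, L\'eautaud and Maci\`a \cite[Theorems 1.2 and 1.3]{ALM} showed that in the disc nothing more is needed: (\ref{OB}) holds for every non-empty arc and (\ref{OI}) for every $\omega$ meeting $\partial\Omega$, with any $T>0$. They point out that the corresponding questions for other domains have been answered in few cases. One is led to the following:
\begin{itemize}
\item {\bf Problem}: {\it Find all ovals in which the Schr\"odinger equation is observable from every boundary arc, or from every open set meeting the boundary.}
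\end{itemize}

The familiar obstructions are quasimodes attached to non-degenerate stable periodic orbits or to KAM tori \cite{R,CV,La}. The difficulty is to find suitable orbits in an {\it arbitrary} oval. Lazutkin's caustics are always present, but their trajectories visit every arc. Let $\beta$ be the billiard map on $B^*\partial\Omega=\{(s,\sigma):|\sigma|<1\}$, and let $\pi(s,\sigma)=s$ be the projection to $\partial\Omega$.

\begin{defn}
An {\em island} is a closed disc $D\subset B^*\partial\Omega$ with smooth boundary such that, for some $n\ge1$, $\beta^nD=D$ and $\beta^n|_{\partial D}$ is smoothly conjugate to a Diophantine rotation. Its {\em chain} is $\Sigma=\bigcup_j\beta^jD$. The island is {\em hidden} if $\pi(\Sigma)\ne\partial\Omega$.
\end{defn}

The classical counterpart of our question is then:
\begin{itemize}
\item {\bf Problem}: {\it Find all ovals which have an island, and all which have a hidden one.}
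\end{itemize}
Dias Carneiro, Oliffson Kamphorst and Pinto-de-Carvalho \cite{DOP1} studied whether elliptic islands exist at least for generic ovals. They obtained them for a dense subset of the ovals that have an elliptic orbit of period two. There are, however, ovals in which all orbits of period two are hyperbolic \cite{K,DOP1}.

We answer both questions.

\begin{theo}\label{MAIN}
For an oval $\Omega$ the following are equivalent.

(a) The Schr\"odinger equation is observable from every non-empty open arc of $\partial\Omega$.

(b) It is observable from every relatively open $\omega\subset\overline\Omega$ which meets $\partial\Omega$.

(c) $\Omega$ is a disc.

\noindent If $\Omega$ is not a disc, there are a neighbourhood $\omega$ of a boundary point, numbers $\lambda_j\to\infty$ and functions $u_j\in C^\infty(\overline\Omega)$ such that
\begin{equation}\label{QM}
u_j=0\ \text{ on }\ \partial\Omega\cup\omega,\qquad \|u_j\|_{L^2}=1,\qquad \|(\Delta+\lambda_j^2)u_j\|_{L^2}=O(\lambda_j^{-1/4}).
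\end{equation}
\end{theo}

\begin{theo}\label{ISL}
The disc has no island. Every other oval has a hidden island which contains an elliptic or parabolic periodic point. If the oval is not an ellipse, such islands occur arbitrarily close to the grazing circle $\{\sigma=1\}$.
\end{theo}

In particular, every oval whose periodic orbits are non-degenerate in the sense of \cite{DOP2} has an elliptic periodic point surrounded by an island. Both theorems come from a dichotomy.

\begin{theo}\label{DICH}
For every oval, at least one of the following holds.

(i) Every neighbourhood of the grazing circle contains the chain of a hidden island with an elliptic or parabolic periodic point in it.

(ii) On an invariant collar of the grazing circle, $\beta$ is $C^1$-conjugate to the shear $(x,y)\mapsto(x+y,y)$ of an annulus $\R/\Z\times(0,c)$.
\end{theo}

To pass from (ii) to ellipses we quote the solution of the near-boundary Birkhoff conjecture from the recent preprints \cite{O1,O2}. It is stated as Theorem \ref{BIRK} and used once, in \S\ref{END}. Theorem \ref{DICH}, and the fact that (a) or (b) implies (ii), do not depend on it.

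The plan of the proof is taken from Toth and Zelditch \cite{TZ}. They showed that a quantum integrable Laplacian with uniformly bounded eigenfunctions is flat, under a finite complexity hypothesis. A trace formula shows that invariant tori are charged by eigenfunctions. Non-concentration then excludes the orbits which project badly to the base. What remains is a regular invariant foliation, and a rigidity theorem identifies the metric. Our first statement follows this pattern.
\medskip

{\it An island is charged by eigenfunctions, and the part of an eigenfunction carried by its chain is a quasimode. Under (a) or (b), every chain therefore projects onto $\partial\Omega$.}
\medskip

In \cite{TZ} integrability is a hypothesis, whereas here it has to be derived. This takes two further statements.
\medskip

{\it If a sufficiently weak resonance is not filled by a circle of periodic points, then it contains a hidden island.}
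\medskip

{\it If all resonances of order at most $N$ are filled by such circles, then, after a change of coordinates, all resonances of order at most $N^{3/2}$ are weak.}
\medskip

Near the grazing circle the resonances of low order are weak. So either there is a first broken resonance, which yields an island, or the changes of coordinates converge.

The main obstacle is that the effective potential of a broken resonance is an arbitrary non-constant smooth function. It may have flat critical points or infinitely many wells, and some wells may be isochronous. Constructions of librational tori such as that of Biasco and Chierchia \cite{BC} work with generic potentials. Lemma \ref{TWIST} below finds, in every potential, an orbit whose twist has a universal lower bound.

Several ingredients are adapted from earlier work. Section 2 is a variant of the classical quasimode constructions, close in spirit to Shnirelman's addendum to \cite{La}. It uses the analysis of boundary operators in \cite{HZ} and the improved Egorov property of \cite{HS}. The iteration in \S\ref{STEP2} is a form of Moser's scheme \cite{Mo}. That circles of periodic points force resonant Fourier coefficients to vanish to first order goes back to Poincar\'e; see \cite{RR} for billiards. A Newton scheme with a double division at resonances appears in \cite{O1}, in the analytic category and with the foliation given in advance.

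\section{Background}

We write $\T=\R/\Z$, $\tau(x,y)=(x+y,y)$, and $|\cdot|_k$ for the $C^k$ norm. Maps of $\T\times\R$ close to $\tau$ are identified with their lifts close to $\tau$. We fix an even $\zeta\in C_0^\infty(-\frac12,\frac12)$ equal to $1$ near $0$.

\subsection{The billiard map}

Let $\gamma(s)$ parametrize $\partial\Omega$ by arclength, and put $\ell(s,s')=|\gamma(s)-\gamma(s')|$. Then $\beta(s,\sigma)=(s',\sigma')$ means that $\sigma=-\ell_s$ and $\sigma'=\ell_{s'}$. Moreover,
\begin{equation}\label{GEN}
\beta^*(\sigma\,ds)-\sigma\,ds=d\ell,\qquad \ell_{ss'}=\ell^{-1}\sqrt{1-\sigma^2}\sqrt{1-\sigma'^2}.
\end{equation}
In the variables $(s,\vartheta)$, where $\sigma=\cos\vartheta$, the map extends smoothly to the grazing circle $\vartheta=0$.

\begin{theo}\cite{MM}\label{NF}
There are coordinates $(x,y)\in\T\times[0,y_0)$, smooth in $(s,\vartheta)$, in which the grazing circle is $\{y=0\}$ and $\beta-\tau$ vanishes to infinite order on it. In these coordinates $\partial_xs>0$, and the invariant area form is $y\,m(x,y)\,dx\wedge dy$ with $m$ smooth and positive.
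\end{theo}

Indeed, Marvizi and Melrose construct a defining function $Z(s,\sigma)$ of $\{\sigma=1\}$ such that $\beta$ agrees to infinite order with the Hamilton flow of $Z$ run for time $\sqrt Z$. Take for $x$ the angle variable of this flow, and for $y$ the quotient of $\sqrt Z$ by its period.

\subsection{Rigidity of integrable ovals}

\begin{theo}\cite[Theorem 1.1]{O1}, \cite{O2}\label{BIRK}
Let $\Omega$ be an oval. Suppose that an invariant open annulus $\mathcal U\subset B^*\partial\Omega$ contains $\{0<\vartheta<\eta\}$ for some $\eta>0$. Suppose also that there is a homeomorphism $\T\times(0,1)\to\mathcal U$ taking each circle $\T\times\{c\}$ to an essential $\beta$-invariant curve. Then $\Omega$ is an ellipse, possibly a disc.
\end{theo}

\subsection{Maps close to the shear}

We use Moser's invariant curve theorem in its $C^\infty$ form.

\begin{theo}\cite{Mo,He,Bo}\label{KAM}
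There are $k_0\ge1$ and $\eta_0>0$ with the following property. Let $G:\T\times[-2,2]\to\T\times\R$ be a smooth embedding with $|G-\tau|_{k_0}\le\eta_0$, such that every smooth graph over $\T$ meets its image. Then $G$ has a smooth invariant graph on which it is smoothly conjugate to the rotation by $(\sqrt5-1)/2$.
\end{theo}

\begin{lem}\label{ITER}
Let $k,n\ge1$, and let $g=g_0+Q$ on $\T\times[-4,4]$, where $g_0(x,y)=(x+\alpha+y/n,y)$. If $n|Q|_k$ is smaller than a constant depending only on $k$, then $g^j$ is defined on $\T\times[-3,3]$ for $j\le n$, and $|g^j-g_0^j|_k\le C_kn|Q|_k$ there.
\end{lem}

\begin{proof}
We have $g^j-g_0^j=\sum_{i<j}(Dg_0)^{j-1-i}\,Q\circ g^i$, and the matrices have norm at most $2$. As long as $|g^i-g_0^i|_k\le1$, the chain rule gives $|Q\circ g^i|_k\le C_k|Q|_k$. The claim follows by induction on $j$.
\end{proof}

\subsection{Eigenfunctions and layer potentials}\label{LAYER}

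Rellich's identity gives, for $w\in H^2\cap H^1_0(\Omega)$ and $\lambda\ge1$,
\begin{equation}\label{REL}
\|\partial_\nu w\|_{L^2(\partial\Omega)}\le C\big(\lambda\|w\|_{L^2}+\|(\Delta+\lambda^2)w\|_{L^2}\big).
\end{equation}
Let $\phi_j$ be an orthonormal basis of eigenfunctions, ordered by eigenvalue. Let $Q$ be a classical pseudodifferential operator of order zero with kernel compactly supported in $\Omega\times\Omega$. The local Weyl law \cite{GL} states that
\begin{equation}\label{WEYL}
\frac1n\sum_{j\le n}\|Q\phi_j\|^2\longrightarrow\frac1{\operatorname{vol}S^*\Omega}\int_{S^*\Omega}|\sigma_Q|^2 .
\end{equation}

Put $h=1/\lambda$, and let $\Op$ denote semiclassical Weyl quantization in the periodic variable $s$; see \cite{Z} for the calculus. An operator is {\it negligible} if it is $O(h^\infty)$ from $L^2$ to every $C^k$. Define
$$\mathcal S\psi(X)=\frac{i\lambda}4\int H^{(1)}_0(\lambda|X-\gamma(s)|)\,\psi(s)\,ds\quad(X\in\overline\Omega),\qquad \mathcal V\psi=\mathcal S\psi|_{\partial\Omega}.$$
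If $\psi$ is smooth, then $\mathcal S\psi\in C^\infty(\overline\Omega)$, with bounds polynomial in $\lambda$, and $(\Delta+\lambda^2)\mathcal S\psi=0$ in $\Omega$. If $\phi$ is a normalized eigenfunction with eigenvalue $-\lambda^2$ and $\psi=h\partial_\nu\phi$, then Green's formula and (\ref{REL}) give
\begin{equation}\label{GREEN}
\phi=\mathcal S\psi,\qquad \mathcal V\psi=0,\qquad\|\psi\|\le C.
\end{equation}

Given $\sigma_1<1$, there is a standard decomposition $\mathcal V=\mathcal V_0+\mathcal V_1+\mathcal V_2$ (compare \cite{HZ}) in which:
\begin{itemize}
\item $\mathcal V_0$ is pseudodifferential, with principal symbol $\frac i2(1-\sigma^2)^{-1/2}$ for $|\sigma|\le\sigma_1$.
\item $\mathcal V_1$ has kernel $h^{-1/2}e^{i\ell/h}b(s,s';h)$, where $b$ is a classical amplitude vanishing near the diagonal. Its leading term is a constant times $\ell^{-1/2}$ on chords with $|\sigma|\le\sigma_1$ at one end.
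\item The product of $\mathcal V_2$, on either side, with an operator microsupported in $\{|\sigma|\le\sigma_1\}$ is negligible.
\end{itemize}
To obtain it, cut the kernel in a thin neighbourhood of the diagonal. Outside, the asymptotics of $H_0^{(1)}$ give $\mathcal V_1$. Inside, $\ell=|s-s'|\kappa(s,s')$ with $\kappa$ smooth and $\kappa(s,s)=1$, and the kernel is
$$\frac1{2\pi h}\int_\R e^{i(s-s')\kappa t/h}\,\tfrac i2(1-t^2+i0)^{-1/2}\,dt.$$
Split this integral by a cutoff in $t$ which is supported in $(-1,1)$ and equals $1$ near $[-\sigma_1,\sigma_1]$. The first part is $\mathcal V_0$. The second is $\mathcal V_2$, by integration by parts in $s$ or $s'$.

\section{Localization on islands}

The aim of this section is the following.

\begin{prop}\label{QUASI}
If $\Omega$ has a hidden island, then there are $\omega,\lambda_j,u_j$ as in (\ref{QM}), and both (a) and (b) of Theorem \ref{MAIN} fail.
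\end{prop}

We fix a hidden island $D$, with period $n$ and chain $\Sigma$.

\subsection{An almost invariant cutoff}

\begin{lem}\label{CUT}
For each $\epsilon>0$ there are real functions $a=a_h$, supported in $\Sigma$, such that for all $k$
$$|a|_k=O(h^{-k\epsilon}),\qquad |a\circ\beta-a|_k=O(h^\infty).$$
For small $h$, $a$ equals a fixed integer $m_0\ge1$ on a fixed neighbourhood of some $z_0\in D$.
\end{lem}

\begin{proof}
Choose coordinates $(\theta,r)$ near $\partial D$, with $r>0$ inside $D$, in which the area is $|d\theta\wedge dr|$ and $\beta^n(\theta,0)=(\theta+\alpha,0)$. Area preservation gives $r\circ\beta^n-r=O(r^2)$.

Suppose that $I=r+O(r^2)$ satisfies $I\circ\beta^n-I=c(\theta)r^k+O(r^{k+1})$, with $k\ge2$. Since $\alpha$ is Diophantine, adding a suitable term $u(\theta)r^k$ to $I$ replaces $c$ by its mean. The mean is zero, for otherwise $\beta^n$ would move a level circle of $I$ strictly to one side of itself and change the enclosed area. By induction and Borel's lemma, there is $I=r+O(r^2)$ with $I\circ\beta^n-I=O(r^\infty)$.

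Let $a_0$ be $1-\zeta(I/h^\epsilon)$ on an inner collar of $\partial D$, extended by $1$ to the rest of $D$ and by $0$ outside $D$. Then $a_0\circ\beta^n-a_0=O(h^\infty)$ with all derivatives. Put $a=\sum_{j=0}^{n-1}a_0\circ\beta^j$, and take $z_0\in D$ off all the circles $\beta^j(\partial D)$.
\end{proof}

\subsection{The commutator with the boundary operator}

Choose $\sigma_0<\sigma_1<1$ with $\Sigma\subset\{|\sigma|<\sigma_0\}$. Let $\Lambda$ and $\Lambda'$ be Fourier multipliers whose symbols are supported in $|\sigma|<\sigma_1$ and equal $(1-\sigma^2)^{1/4}$ and $(1-\sigma^2)^{-1/4}$, respectively, for $|\sigma|\le\sigma_0$. Put $\mathcal T=\Lambda\mathcal V\Lambda$ and $A=\Op(a)$.

\begin{lem}\label{COMM}
If $\epsilon$ is small enough, then $\|[\mathcal T,A]\|_{L^2\to L^2}=O(h^{7/4})$.
\end{lem}

\begin{proof}
Write $\mathcal T_i=\Lambda\mathcal V_i\Lambda$. The operator $\mathcal T_2$ is negligible. Each remainder below is controlled by a fixed number of derivatives of $a$, so the constant $C$ in the exponents does not depend on $\epsilon$. The symbol of $\mathcal T_0$ is $\frac i2+O(h)$ near $\Sigma$, and hence $[\mathcal T_0,A]=O(h^{2-C\epsilon})$.

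The kernel of $\mathcal T_1$, with input variable $s$ and output variable $s'$, is $h^{-1/2}e^{i\ell/h}(b_0+O(h))$. By (\ref{GEN}), $b_0=c\,\ell_{ss'}^{1/2}$ near the chords of $\Sigma$, for a constant $c\neq0$. We apply the expansion
$$e^{-i\varphi/h}\Op(a)(e^{i\varphi/h}b)=a(\cdot,\varphi')\,b+\frac hi\Big(vb'+\frac12v'b\Big)+O(h^{2-C\epsilon}),\qquad v=a_\sigma(\cdot,\varphi'),$$
to $A$ in the variable $s'$, and to the transpose of $\Op(\tilde a)$ in the variable $s$. Here $\tilde a=a\circ\beta$, and the transpose has symbol $\tilde a(s,-\sigma)$.

In $A\mathcal T_1-\mathcal T_1\Op(\tilde a)$ the leading terms cancel, because $a(s',\ell_{s'})=\tilde a(s,-\ell_s)$. Call this common value $f(s,s')$. The remaining amplitude is
$$\frac hi\Big(Xb_0+\frac12(\operatorname{div}X)b_0\Big)+O(h^{2-C\epsilon}),\qquad X=\tilde a_\sigma(s,-\ell_s)\,\partial_s+a_\sigma(s',\ell_{s'})\,\partial_{s'}.$$
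Differentiating the two expressions for $f$ gives $\ell_{ss'}X=-f_{s'}\partial_s+f_s\partial_{s'}$. Thus $\operatorname{div}(b_0^2X)=0$, and the term of order $h$ vanishes.

The remainder is $O(h^{2-C\epsilon})$ in $C^2$ and is negligible near the diagonal. Since $\ell_{ss'}\ne0$, the $L^2$ estimate for non-degenerate oscillatory integrals bounds the corresponding operator by $O(h^{2-C\epsilon})$. Finally, $\Op(\tilde a-a)$ is negligible. It suffices to take $C\epsilon\le\frac14$.
\end{proof}

\subsection{Charge of an island}

\begin{proof}[Proof of Proposition \ref{QUASI}]
Take an interior point of the chord issuing from $z_0$, together with the direction of that chord. Let $Q$ be as in (\ref{WEYL}), elliptic at this covector and microsupported in a small conic neighbourhood of it. By (\ref{WEYL}), there is a sequence of eigenfunctions $\phi$ with $\lambda\to\infty$ and $\|Q\phi\|\ge c>0$.

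Choose $s_*\notin\pi(\Sigma)$ and a function $\chi_*(s)$ equal to $1$ near $\pi(\Sigma)$ and to $0$ near $s_*$. With $\psi=h\partial_\nu\phi$, put
$$\tilde\psi=\chi_*\Lambda A\Lambda'\psi,\qquad u=\mathcal S\tilde\psi,\qquad f=u|_{\partial\Omega}=\mathcal V\tilde\psi.$$
We establish three properties of the Helmholtz solution $u$.

{\it Its boundary value is small.} Since $\Sigma$ is $\beta$-invariant, \S\ref{LAYER} shows that $(1-\Lambda'\Lambda)\mathcal V\Lambda A$ and $A\Lambda\mathcal V(1-\Lambda\Lambda')$ are negligible. So is $(1-\chi_*)\Lambda A$. Modulo $O(h^\infty)$ in $C^\infty$, we therefore have $f=\Lambda'\mathcal TA\Lambda'\psi$ and $A\mathcal T\Lambda'\psi=A\Lambda\mathcal V\psi=0$. Hence $f=\Lambda'[\mathcal T,A]\Lambda'\psi+O(h^\infty)$. By Lemma \ref{COMM},
\begin{equation}\label{BV}
\|\partial_s^kf\|_{L^2}=O(h^{7/4-k})\qquad(k\ge0).
\end{equation}

{\it It is small near $\gamma(s_*)$.} By strict convexity, the union of the chords of $\Sigma$ is a compact set which does not contain $\gamma(s_*)$. For $X\in\overline\Omega$ near $\gamma(s_*)$ and $s\in\operatorname{supp}\chi_*$, the kernel of $\mathcal S$ is smooth with phase $|X-\gamma(s)|$, and $(s,-\partial_s|X-\gamma(s)|)\notin\Sigma$. By non-stationary phase, $u=O(h^\infty)$ with all derivatives on a neighbourhood $\omega'$ of $\gamma(s_*)$ in $\overline\Omega$.

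{\it It has mass.} The kernel of $Q\mathcal S$ has the same phase. Its amplitude is negligible unless $(s,-\partial_s|X-\gamma(s)|)$ is close to $z_0$. Microlocally near $z_0$ we have $\tilde\psi=m_0\psi$. By (\ref{GREEN}), $Qu=m_0Q\phi+O(h^\infty)$, and so $\|u\|_{L^2}\ge c'>0$.

Use the coordinates $(s,\varrho)$ near $\partial\Omega$, where $\varrho$ is the distance to the boundary. Put $w=\zeta(\varrho/h)f(s)$. By (\ref{BV}), $\|w\|=O(h^{9/4})$ and $\|(\Delta+\lambda^2)w\|=O(h^{1/4})$. The function $u-w$ vanishes on $\partial\Omega$, and is $O(h^\infty)$ with all derivatives near $\gamma(s_*)$. Cutting it off on a smaller neighbourhood $\omega$ and normalizing gives (\ref{QM}).

Finally, let $r_j=(\Delta+\lambda_j^2)u_j$ and $e_j(t)=e^{it\Delta}u_j-e^{-it\lambda_j^2}u_j$. Duhamel's formula gives $\|e_j(t)\|\le|t|\,\|r_j\|$, and clearly $\|(\Delta+\lambda_j^2)e_j(t)\|\le2\|r_j\|$. Since $e^{it\Delta}u_j=e_j(t)$ on $\omega$, inequality (\ref{OI}) fails for every $T$. By (\ref{REL}), $\|\partial_\nu e_j(t)\|=o(\lambda_j)$ uniformly on $[0,T]$, while $\|\nabla u_j\|\sim\lambda_j$. So (\ref{OB}) fails for every $T$ on any arc contained in $\omega$.
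\end{proof}

\section{Islands in weak resonances}

\subsection{Twist in an arbitrary potential}

Let $U\in C^\infty(\R)$ be $1$-periodic, with $\min U=U(\xi_0)=0$, $\max U=1$ and $|U''|\le L$, where $L\ge1$. Put $H=\frac12\eta^2+U(\xi)$. For $0<e\le1$, let $J_e$ be the component of $\{U<e\}$ containing $\xi_0$. If $U'\ne0$ at both ends of $J_e$, the part of $\{H=e\}$ over $\overline{J_e}$ is a closed orbit $\mathcal C_e$, with period
$$T(e)=\sqrt2\int_{J_e}(e-U)^{-1/2}\,d\xi .$$

\begin{lem}\label{TWIST}
There is $E\le1-\frac1{8L}$ such that $\mathcal C_E$ is a closed orbit and
$$|\nabla H|\ge\frac1{4\sqrt L}\ \text{ on }\mathcal C_E,\qquad \frac1L\le T(E)\le4,\qquad T'(E)\ge4 .$$
\end{lem}

\begin{proof}
The length $|J_e|$ is non-decreasing, left continuous and at most $1$. So $|J_e|-2e$ is lower semicontinuous. It exceeds $-1$ for $e\le\frac12$, and is at most $-1$ at $e=1$. Let $E\in(\frac12,1]$ be a point where it attains its minimum. Write $J_E=(\xi_-,\xi_+)$ and
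$$G(t)=|\{\xi\in J_E:U(\xi)\ge E-t\}|.$$
For $t<E$, minimality gives $G(t)\le|J_E|-|J_{E-t}|\le2t$. Hence
\begin{equation}\label{GB}
G(t)\le\min(2t,1)\qquad(t>0).
\end{equation}

If $U'$ vanished at $\xi_+$ or $\xi_-$, we would have $G(t)\ge c\sqrt t$ for small $t$, contrary to (\ref{GB}). Thus both ends are regular, $E<1$, and $|J_e|$ is smooth near $E$. Its derivative at $E$ is
$$2=|U'(\xi_-)|^{-1}+|U'(\xi_+)|^{-1}.$$
So $|U'(\xi_\pm)|\ge\frac12$, which gives $|J_E|\ge1/L$. The inequality $U'^2\le2L(1-U)$ gives $1-E\ge1/(8L)$.

Let $(\xi,\eta)\in\mathcal C_E$ and $\varepsilon=1/(4L)$. There is an interval of length $\varepsilon$ in $J_E$ with $\xi$ as an end. On it, $U\ge E-\frac12\eta^2-|U'(\xi)|\varepsilon-\frac12L\varepsilon^2$. By (\ref{GB}),
$$\tfrac34\varepsilon\le\eta^2+2|U'(\xi)|\varepsilon.$$
Thus $|U'(\xi)|\ge\frac14$ or $\eta^2\ge\frac1{16L}$, which is the gradient bound. Also $T(E)\ge\sqrt2|J_E|$, and (\ref{GB}) gives
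$$T(E)=\frac1{\sqrt2}\int_0^\infty G(t)\,t^{-3/2}\,dt\le4.$$

It remains to bound $T'$. Fix an interval $J$ slightly larger than $J_E$, and put $m(e)=|J\cap\{U<e\}|$. Near $E$ we have $m(e)=|J_e|$, so $m'(E)=2$ and $G(t)=m(E)-m(E-t)=2t+O(t^2)$. For $e$ near $E$,
$$\sqrt2\,T(e)=\int_0^\infty\big(m(e)-m(e-t)\big)\,t^{-3/2}\,dt.$$
For small $t_0$, the part $t<t_0$ has derivative $O(t_0^{1/2})$. The rest equals
$$2m(e)t_0^{-1/2}-\int_{-\infty}^{e-t_0}m(u)(e-u)^{-3/2}\,du,$$
and its derivative at $E$ is
$$4t_0^{-1/2}+G(t_0)t_0^{-3/2}-\frac32\int_{t_0}^\infty\frac{G(t)}{t^{5/2}}\,dt=\frac32\int_{t_0}^\infty\frac{2t-G(t)}{t^{5/2}}\,dt+O(t_0^{1/2}).$$
Let $t_0\to0$. By (\ref{GB}) the last integrand is non-negative, and
$$T'(E)\ge\frac3{2\sqrt2}\int_{1/2}^\infty(2t-1)\,t^{-5/2}\,dt=4.\qedhere$$
\end{proof}

\subsection{Librational circles}

Put $l=k_0+5$, with $k_0$ as in Theorem \ref{KAM}.

\begin{prop}\label{PEND}
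There are $\delta,\mu_0\in(0,\frac14)$ with the following property. Let $0<\mu<\mu_0$ and $M=\mu^{-\delta}$. On $\T\times[-1/M,1/M]$, let
$$F(x,v)=(x+v,\;v+B(x,v))$$
be a smooth embedding which preserves a smooth form $\rho\,dx\wedge dv$. Put $w=B(\cdot,0)$, and assume that
$$|B|_l\le1,\qquad|w|_0=\mu^2,\qquad|w|_l\le M\mu^2,\qquad\rho\ge1/M,\qquad|\rho|_l\le M.$$
Assume also that $-\int_0^{w(x)}\rho(x,v)\,dv$ is the derivative of a periodic function $V$. Let $X_*$ be the set where $V$ is maximal.

Then $F$ has an island $D$ containing an elliptic or parabolic fixed point, and every circle $F^i(\partial D)$, $i\ge0$, lies in
\begin{equation}\label{WHERE}
\{|v|\le\mu^{1/2},\ \operatorname{dist}(x,X_*)\ge\mu^{1/4}\}.
\end{equation}
\end{prop}

\begin{proof}
In this proof $C$ depends only on $k_0$. We choose $\delta$ at the end so that $C\delta<\frac18$ for each such constant, and then take $\mu_0$ small. The symbol $\mathcal O(\mu^\alpha)$ denotes a function of $C^{k_0}$ norm at most $M^C\mu^\alpha$.

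{\it Reduction to a pendulum.} The invariance of the area form reads
\begin{equation}\label{AREA}
1+B_v-B_x=\frac{\rho(x,v)}{\rho(x+v,v+B)}.
\end{equation}
Put $\rho_0=\rho(\cdot,0)$. Evaluating (\ref{AREA}) and its $v$-derivative at $v=0$ gives
$$B_v(x,0)=\mathcal O(\mu^2),\qquad B_{vv}(x,0)=-\rho_0'/\rho_0+\mathcal O(\mu^2).$$
Moreover, $V'=-\rho_0w+\mathcal O(\mu^4)$. Let $\nu=(\max V-\min V)^{1/2}$. We have $\mu^2/M\le|V'|_0\le M\mu^2$, $|V''|_0\le M^C\mu^2$ and $|V'|_0^2\le2\nu^2|V''|_0$. It follows that $M^{-C}\mu\le\nu\le M^C\mu$.

Put $Z=\int_0^1\sqrt{\rho_0}$ and
$$\xi=\frac1Z\int_0^x\sqrt{\rho_0},\qquad\eta=\frac{\sqrt{\rho_0(x)}\,v}{\nu},\qquad U(\xi)=\frac{V(x)-\min V}{\nu^2},\qquad t=\frac\nu Z.$$
Then $|U|_l\le M^C$. In the variables $(\xi,\eta)$, on $|\eta|\le2$, we have $v=\mathcal O(\mu)$ and
$$B=w-\frac{\rho_0'}{2\rho_0}v^2+\mathcal O(\mu^3).$$
The terms in $v^2$ cancel in $\sqrt{\rho_0(x+v)}\,(v+B)$. Therefore
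\begin{equation}\label{EULER}
F(\xi,\eta)=(\xi+t\eta,\ \eta-tU'(\xi))+\mathcal O(\mu^2).
\end{equation}
Up to $\mathcal O(\mu^2)$, this is the time $t$ map of $H=\frac12\eta^2+U$.

{\it Angle coordinates.} Apply Lemma \ref{TWIST} with $L=M^C$, and parametrize $\mathcal C_E$ by arclength. Its length is at most $M^C$. For $|e-E|\le M^{-C}$, the flow of $\nabla H/|\nabla H|^2$ carries $\mathcal C_E$ to $\mathcal C_e$. This gives coordinates on an annulus which, together with their inverse, have derivatives up to order $k_0+2$ bounded by $M^C$.

Time along $\mathcal C_e$ is the integral of $|\nabla H|^{-1}$ with respect to arclength. Hence $\varpi(e)=1/T(e)$ and the angle $\theta=\varpi\cdot\text{time}\in\T$ obey bounds of the same kind. So does the inverse of the map $(\theta,H)$, whose Jacobian is $\pm\varpi$. In these coordinates (\ref{EULER}) becomes
$$F(\theta,e)=(\theta+t\varpi(e),\,e)+\mathcal O(\mu^2),\qquad\tfrac14\le|\varpi'(E)|\le M^C.$$

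{\it The invariant circle.} Let $n=\lceil\mu^{-5/4}\rceil$ and $\kappa=(nt\varpi'(E))^{-1}$, so that $M^{-C}\mu^{1/4}\le|\kappa|\le M^C\mu^{1/4}$. Substitute $e=E+\kappa r$. For $|r|\le4$,
$$F(\theta,r)=(\theta+t\varpi(E)+r/n,\,r)+Q,$$
where
$$n|Q|_{k_0}\le nM^C\big(t\kappa^2+\mu^2/|\kappa|\big)\le M^C\mu^{1/4}.$$
Apply Lemma \ref{ITER}, and translate $r$ by the fractional part of $nt\varpi(E)$. Then $F^n$ is within $\eta_0$ of $\tau$ in $C^{k_0}(\T\times[-2,2])$.

A graph in this annulus bounds a disc in the $(x,v)$ strip, and its successive images bound discs of the same area. So it meets its image under $F^n$. Theorem \ref{KAM} now gives the boundary of an island $D$. Its images stay in $|e-E|\le4|\kappa|$, where $U\le1-M^{-C}$ and $|v|\le M^C\mu$. This implies (\ref{WHERE}).

Finally, $D$ contains the point $(x_0,0)$ corresponding to $(\xi_0,0)$. As $x_0$ is a minimum of $V$, we have $w(x_0)=0$ and $-1\le w'(x_0)\le0$. So this point is fixed, and by (\ref{AREA}) the trace of $DF$ there is $2+w'(x_0)\in[1,2]$.
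\end{proof}

\section{Proof of the Theorems}

We begin with Theorem \ref{DICH}, and assume that (i) fails. Step 1 shows that all weak resonances are then intact. Step 2 uses this to improve the normal form. Step 3 iterates the two.

Fix integers
$$k\ge4l/\delta,\qquad K\ge k+4+6/\delta,\qquad R=7K.$$
From now on, constants may depend on these integers and on $\Omega$. We use the coordinates of Theorem \ref{NF}. Let $d>0$ be small, and in particular such that $\{0<y\le2d\}$ contains no chain as in (i).

Cut off $\beta-\tau$ between $y=2d$ and $y=3d$, and extend it by zero to $y\le0$. This gives a smooth diffeomorphism $f_0$ of $\T\times\R$ with
$$f_0=\tau\ \ (y\le0),\qquad f_0=\beta\ \ (0\le y\le2d),\qquad|f_0-\tau|_R=O(d^\infty).$$

\begin{defn}
Let $N\ge d^{-4}$. A {\em normal form of order $N$} consists of a number $d'\in[d/2,d]$ and smooth diffeomorphisms $f=\tau+P$ and $\Psi$ of $\T\times\R$ such that
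$$|P|_0\le N^{-K},\qquad|P|_R\le N^{R-2K},\qquad|\Psi-\id|_{l+1}\le d^2,$$
and $f_0\Psi=\Psi f$ on $\{y\le d'\}$.

A reduced fraction $p/q$ is {\em intact} for $f$ if for each $x$ there is $y$ with
$$f^q(x,y)=(x+p,y),\qquad\det Df^q(x,y)=1.$$
\end{defn}

By interpolation, a normal form satisfies
\begin{equation}\label{INT}
|P|_i\le CN^{i-K}\qquad(0\le i\le R).
\end{equation}

\subsection{Step 1: weak resonances are intact}

\begin{lem}\label{INTACT}
For a normal form of order $N$, every fraction $p/q\le d'-\frac14N^{-1/2}$ with $q\le N$ is intact.
\end{lem}

\begin{proof}
If $p\le0$, the curve $\Psi^{-1}\{y=p/q\}$ supplies the required points. Let $p\ge1$.

{\it The return map.} Use the variable $Y=qy-p$, and put $F=f^q-(p,0)$. By Lemma \ref{ITER} and (\ref{INT}), $|F-\tau|_k\le CN^{k+2-K}$ on $|Y|\le3$. The same lemma shows that the maps $f^i$, $i\le q$, are uniformly Lipschitz in $(x,Y)$.

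Replace $Y$ by $v=x\circ F-x$. This change of variables is $C^k$-close to the identity, and it brings $F$ to the form $(x+v,v+B)$ with
$$|B|_k\le CN^{k+2-K}\le N^{-6/\delta}\qquad\text{on }|v|\le1.$$

The first $q$ iterates of the strip $|v|\le1/N$ stay in $|Y|\le2/N$, hence in $\frac1{2N}\le y\le d'$. The curve $\Psi^{-1}\{y=0\}$ consists of fixed points of the lift $f$, so it lies in $|y|\le N^{-K}$. It follows that $c/N\le y\circ\Psi\le2d$ on these iterates.

On the strip, $F$ is therefore $\beta^q$ written in new coordinates. By Theorem \ref{NF}, its invariant density satisfies $\rho\ge cN^{-2}$ and $|\rho|_l\le C$. The arclength coordinate satisfies
\begin{equation}\label{ARC}
\partial_xs\ge c,\qquad|\partial_vs|\le C.
\end{equation}

If $w=B(\cdot,0)$ vanishes identically, then $F$ fixes every point of $\{v=0\}$. Area preservation gives $\det DF=1$ there, so $p/q$ is intact. We suppose that $\mu^2=|w|_0>0$ and derive a contradiction.

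{\it An island.} We have $M=\mu^{-\delta}\ge N^3$, and interpolation gives $|w|_l\le C\mu^{2-2l/k}\le M\mu^2$. By (\ref{GEN}),
$$F^*(\sigma\,ds)-\sigma\,ds=d\mathcal L,$$
where $\mathcal L$ is the total length of the first $q$ chords. The image of $\{v=0\}$ under $F$ is the graph of $w$. By Stokes' theorem the signed area between these two curves is zero, so $V$ is periodic. All hypotheses of Proposition \ref{PEND} hold. We obtain an island $D$ of $\beta$ which contains an elliptic or parabolic periodic point, and whose chain lies in $\{0<y\le2d\}$.

{\it The island is hidden.} If $(x_1,0)$ and $(x_2,0)$ are fixed by $F$, Stokes' theorem also gives
$$V(x_2)-V(x_1)=\pm\big(\mathcal L(x_2,0)-\mathcal L(x_1,0)\big).$$
All fixed points of $F$ lie on $\{v=0\}$, and $\mathcal L$ is constant along each $q$-periodic orbit of $f$. The set $Z_*=X_*\times\{0\}$ consists of fixed points of $F$. It follows that $f(Z_*)=Z_*$.

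Fix $z_*\in Z_*$. Let $z$ lie in the $F$-orbit of $\partial D$, and let $z'=f^iz$ with $0\le i<q$. By (\ref{WHERE}) and the Lipschitz bounds,
$$\mu^{1/4}\le\operatorname{dist}(Fz,f^{q-i}z_*)\le C\operatorname{dist}(z',z_*)$$
and
$$|v(z')|\le|Fz'-z'|\le C|Fz-z|\le C\mu^{1/2}.$$
By (\ref{ARC}), the distance between $s(z')$ and $s(z_*)$ is at least $c\mu^{1/4}-C\mu^{1/2}>0$. So the fibre $\{s=s(z_*)\}$ meets no boundary circle of the chain. The fibre is connected and leaves every compact set, so it misses the discs too. Thus $D$ is hidden, contrary to the choice of $d$.
\end{proof}

\subsection{Step 2: intact resonances can be removed}\label{STEP2}

\begin{lem}\label{NEWTON}
Given a normal form of order $N$, put $N_+=N^{3/2}$. There are smooth diffeomorphisms $\Phi=\id+W$ and $f_+=\tau+P_+$ such that $f\Phi=\Phi f_+$ on $\{y\le d'-N^{-1/2}\}$ and
$$|W|_i\le CN^{i+3-K}\ \ (i\le R),\qquad|P_+|_0\le N_+^{-K},\qquad|P_+|_R\le N_+^{R-2K}.$$
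\end{lem}

\begin{proof}
Write $P=(a,b)$. A subscript $m$ denotes the $m$th Fourier coefficient in $x$. Put $d_1=d'-\frac14N^{-1/2}$ and $d_2=d'-\frac12N^{-1/2}$.

{\it Resonant coefficients.} Let $p/q\le d_1$ with $q\le N$. By Lemma \ref{INTACT}, each $x$ is the initial abscissa of a periodic orbit $(x_i,y_i)$ of type $p/q$. Since $x_q=x+p$, we have $|y_i-p/q|\le Cq|P|_0$ and $|x_i-x-ip/q|\le Cq^2|P|_0$.

Along this orbit the sum of $b$ vanishes. So does the sum of
$$\log\det Df=a_x+b_y-b_x+O(|P|_1^2).$$
Replace the orbit by the points $(x+ip/q,p/q)$. By (\ref{INT}), the averages of $b$ and of $a_x+b_y-b_x$ over these points are $O(N^{3-2K})$ and $O(N^{4-2K})$ respectively, uniformly in $x$. Such averaging preserves the $m$th Fourier coefficient when $mp/q\in\Z$. For these $m$, with $|m|\le N$, we obtain
\begin{equation}\label{RES}
|b_m(p/q)|+|(b_m'+2\pi im\,a_m)(p/q)|\le CN^{4-2K}.
\end{equation}

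Let $\tilde P=(\tilde a,\tilde b)$ be obtained from $P$ by the Fourier multiplier $\zeta(\cdot/N)$ in both variables. Then
$$|\tilde P|_i\le C_iN^{i-K}\ \ (i\ge0),\qquad|\tilde P|_R\le CN^{R-2K},\qquad|P-\tilde P|_1\le CN^{1-2K}.$$
In particular, (\ref{RES}) also holds for $\tilde P$.

{\it The linearized equation.} Put $c=\tilde b+\tilde a\circ\tau-\tilde a$ and $e_m(y)=e^{2\pi imy}-1$. Then $c_m=\tilde b_m+e_m\tilde a_m$, and $c_m=0$ for $|m|\ge N$. For $m\neq0$, (\ref{RES}) says that
$$|c_m|+|c_m'|\le CN^{4-2K}\quad\text{at all points of }m^{-1}\Z\cap(-\infty,d_1].$$

For $m=0$, (\ref{RES}) bounds $c_0$ at all multiples of $1/\lfloor N\rfloor$ not exceeding $d_1$. Lagrange interpolation at the $R$ such points just below $y$ gives
$$|c_0(y)|\le C\big(N^{4-2K}+N^{-R}|c_0|_R\big)\le CN^{4-2K}\qquad(y\le d_1).$$

For $0<|m|<N$, define
$$r_m(y)=\sum_{y_0\in m^{-1}\Z}\zeta(N(y-y_0))\big(c_m(y_0)+c_m'(y_0)(y-y_0)\big),\qquad u_m=\frac{c_m-r_m}{e_m^2}.$$
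The summands have disjoint supports. Hence $|r_m|\le CN^{4-2K}$ for $y\le d_2$, and $|c_m-r_m|_i\le C_iN^{i-K}$ on $\R$.

The numerator of $u_m$ vanishes to second order at each $y_0$, and division by $(y-y_0)^2$ costs two derivatives. On $|y-y_0|\le\frac1{2|m|}$, the $i$th derivative of $(y-y_0)^2/e_m^2$ is $O(N^i)$. So $u_m$ is smooth and $|u_m|_i\le C_iN^{i+2-K}$. Put
$$u=\sum_{0<|m|<N}u_me^{2\pi imx},\qquad W=(u,\ u\circ\tau-u-\tilde a).$$
Then $W$ is real and satisfies the stated bounds. Direct substitution gives
\begin{align*}
D\tau\cdot W+\tilde P-W\circ\tau&=\big(0,\ c-u\circ\tau^2+2u\circ\tau-u\big)\\
&=\Big(0,\ c_0+\sum_{0<|m|<N}r_me^{2\pi imx}\Big).
\end{align*}

{\it The new error.} The difference $f\Phi-\Phi\tau$ is the sum of the last expression, $P-\tilde P$ and $P\circ\Phi-P$. It is therefore $O(N^{5-2K})$ for $y\le d_2$. Since $\Phi^{-1}$ is $2$-Lipschitz, the same holds for $P'=\Phi^{-1}f\Phi-\tau$.

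To bound the derivatives of $P'$, conjugate the lifted maps by $z\mapsto Nz$. This dilation commutes with $\tau$, and turns $P$ and $W$ into functions of $C^R$ norm $O(N^{4-K})$. By the chain rule and the inverse function theorem, the rescaled $P'$ is bounded in $C^R$. Thus $|P'|_i\le CN^i$ for $i\le R$.

Let $P_+=\chi(y)P'$, where $\chi=1$ for $y\le d'-N^{-1/2}$, $\chi=0$ for $y\ge d_2$, and $|\chi|_i\le CN^{i/2}$. Since $K\ge12$ and $N$ is large,
$$|P_+|_0\le CN^{5-2K}\le N^{-3K/2},\qquad|P_+|_R\le CN^{7K}\le N^{15K/2}=N_+^{R-2K}.\qedhere$$
\end{proof}

\subsection{Step 3: the invariant foliation}

For small $d$, the triple $(d,f_0,\id)$ is a normal form of order $N_0=d^{-4}$. Starting from $d_0=d$ and $\Psi_0=\id$, apply Lemma \ref{NEWTON} repeatedly, with
$$N_{j+1}=N_j^{3/2},\qquad d_{j+1}=d_j-N_j^{-1/2},\qquad\Psi_{j+1}=\Psi_j\Phi_j.$$
We have $\sum N_j^{-1/2}<d/2$, and $\Phi_j$ maps $\{y\le d_{j+1}\}$ into $\{y\le d_j\}$. The chain rule gives
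$$|\Psi_{j+1}-\id|_{l+1}\le(1+C|W_j|_{l+1})\,|\Psi_j-\id|_{l+1}+|W_j|_{l+1},$$
and $\sum|W_j|_{l+1}\le C\sum N_j^{-1}\le Cd^4$. So every stage is again a normal form.

Since $|\Psi_{j+1}-\Psi_j|_1\le C|W_j|_1$, the maps $\Psi_j$ converge in $C^1$ to a diffeomorphism $\Psi$ with $|\Psi-\id|_1\le d^2$. Also $f_j\to\tau$ uniformly. Hence
$$f_0\Psi=\Psi\tau\qquad\text{on }\{y\le d/2\}.$$
The circle $\Psi\{y=0\}$ consists of fixed points of the lift $f_0$, so it is $\{y=0\}$. Thus $\Psi(\T\times(0,d/2))$ is a collar of the grazing circle, and $f_0=\beta$ on it. This is (ii), and Theorem \ref{DICH} is proved. \qed

\subsection{Completion of the proofs}\label{END}

\begin{proof}[Proof of Theorem \ref{ISL}]
In the disc, $\sigma$ is conserved. The boundary of an island contains a dense orbit, so it would be a level circle of $\sigma$. Such a circle does not bound a disc.

If $\Omega$ is not an ellipse, Theorem \ref{BIRK} excludes alternative (ii) of Theorem \ref{DICH}. So (i) holds.

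Let $\Omega$ be an ellipse with semi-axes $a>b$. We use its classical phase portrait \cite{Ta}. The chords which cross the open segment between the foci form two open discs, exchanged by $\beta$. Each is centred at a point of the minor axis orbit. Away from the centre it is foliated by smooth circles on which $\beta^2$ is smoothly conjugate to a rotation.

At the centre, the trace of $D\beta^2$ is $4(1-2b^2/a^2)^2-2\in[-2,2)$, so the limiting rotation number is not an integer. At the separatrix of the hyperbolic major axis orbit, the rotation number tends to an integer. By continuity it takes a Diophantine value, and we obtain an island containing the centre. No chord of its chain ends at an end of the major axis, so the island is hidden.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN}]
That (c) implies (a) and (b) is the theorem of \cite{ALM} quoted in the Introduction. If $\Omega$ is not a disc, it has a hidden island by Theorem \ref{ISL}. Proposition \ref{QUASI} then gives (\ref{QM}) and shows that (a) and (b) fail.
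\end{proof}

\section{Problems and Conjectures}

\subsection{Eigenfunctions}

The error in (\ref{QM}) is much smaller than the mean spacing of the eigenvalues. Still, $u_j$ might be a combination of many eigenfunctions with very close eigenvalues. For this reason our argument does not decide the following.

\begin{conj}
Let $\Omega$ be an oval. Suppose that for every arc $\Gamma$ there is $c>0$ such that every normalized Dirichlet eigenfunction with eigenvalue $-\lambda^2$ satisfies $\|\partial_\nu\phi\|_{L^2(\Gamma)}\ge c\lambda$. Then $\Omega$ is a disc.
\end{conj}

\subsection{Points of zero curvature}

The induction starts from Theorem \ref{NF}, which needs positive curvature. We do not know whether a smooth convex domain whose curvature vanishes somewhere can be observable from every arc.

\subsection{Prescribed arcs}

Theorem \ref{MAIN} produces one boundary point near which observation fails. If $\Omega$ is not a disc, does every boundary point have a neighbourhood from which it fails?

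\begin{thebibliography}{DOP2}

\bibitem[ALM]{ALM} N. Anantharaman, M. L\'eautaud and F. Maci\`a, Wigner measures and observability for the Schr\"odinger equation on the disk, Invent. Math. 206 (2016), 485--599.

\bibitem[BC]{BC} L. Biasco and L. Chierchia, Singular KAM theory, arXiv:2309.17041.

\bibitem[Bo]{Bo} J.-B. Bost, Tores invariants des syst\`emes dynamiques hamiltoniens, Ast\'erisque 133--134 (1986), 113--157.

\bibitem[CV]{CV} Y. Colin de Verdi\`ere, Quasi-modes sur les vari\'et\'es riemanniennes, Invent. Math. 43 (1977), 15--52.

\bibitem[DOP1]{DOP1} M. J. Dias Carneiro, S. Oliffson Kamphorst and S. Pinto-de-Carvalho, Elliptic islands in strictly convex billiards, Ergodic Theory Dynam. Systems 23 (2003), 799--812.

\bibitem[DOP2]{DOP2} M. J. Dias Carneiro, S. Oliffson Kamphorst and S. Pinto-de-Carvalho, Generic oval billiards, arXiv:0705.0948.

\bibitem[DJN]{DJN} S. Dyatlov, L. Jin and S. Nonnenmacher, Control of eigenfunctions on surfaces of variable curvature, J. Amer. Math. Soc. 35 (2022), 361--465.

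\bibitem[GL]{GL} P. G\'erard and \'E. Leichtnam, Ergodic properties of eigenfunctions for the Dirichlet problem, Duke Math. J. 71 (1993), 559--607.

\bibitem[HZ]{HZ} A. Hassell and S. Zelditch, Quantum ergodicity of boundary values of eigenfunctions, Comm. Math. Phys. 248 (2004), 119--168.

\bibitem[He]{He} M. Herman, Sur les courbes invariantes par les diff\'eomorphismes de l'anneau, Vol. 1, Ast\'erisque 103--104 (1983).

\bibitem[HS]{HS} M. Hitrik and J. Sj\"ostrand, Non-selfadjoint perturbations of selfadjoint operators in 2 dimensions I, Ann. Henri Poincar\'e 5 (2004), 1--73.

\bibitem[J]{J} S. Jaffard, Contr\^ole interne exact des vibrations d'une plaque rectangulaire, Portugal. Math. 47 (1990), 423--429.

\bibitem[K]{K} V. V. Kozlov, Two-link billiard trajectories: extremal properties and stability, J. Appl. Math. Mech. 64 (2000).

\bibitem[La]{La} V. F. Lazutkin, KAM Theory and Semiclassical Approximations to Eigenfunctions, with an addendum by A. I. Shnirelman, Springer, 1993.

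\bibitem[Le]{Le} G. Lebeau, Contr\^ole de l'\'equation de Schr\"odinger, J. Math. Pures Appl. 71 (1992), 267--291.

\bibitem[MM]{MM} S. Marvizi and R. Melrose, Spectral invariants of convex planar regions, J. Differential Geom. 17 (1982), 475--502.

\bibitem[Mo]{Mo} J. Moser, On invariant curves of area-preserving mappings of an annulus, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1962), 1--20.

\bibitem[O1]{O1} OpenAI, Continuous phase foliations create analytic caustic collars, preprint, 24 September 2026, github.com/openai/math, result 147.

\bibitem[O2]{O2} OpenAI, Rigidity of smooth billiards with a continuous caustic collar, preprint, 24 September 2026, github.com/openai/math, result 147.

\bibitem[R]{R} J. Ralston, Approximate eigenfunctions of the Laplacian, J. Differential Geom. 12 (1977), 87--100.

\bibitem[RR]{RR} R. Ram\'{\i}rez-Ros, Break-up of resonant invariant curves in billiards and dual billiards associated to perturbed circular tables, Phys. D 214 (2006), 78--87.

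\bibitem[Ta]{Ta} S. Tabachnikov, Geometry and Billiards, Amer. Math. Soc., 2005.

\bibitem[TZ]{TZ} J. A. Toth and S. Zelditch, Riemannian manifolds with uniformly bounded eigenfunctions, Duke Math. J. 111 (2002), 97--132.

\bibitem[Z]{Z} M. Zworski, Semiclassical Analysis, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
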